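# LARGE COVERS OF HYPERBOLIC 3-ORBIFOLDS IN EVERY DEGREE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper is concerned with the degrees and covering groups of those finite covers of a hyperbolic 3-orbifold whose fundamental groups have non-abelian free quotients. A group is *large* if it has a finite index subgroup with such a quotient. Lackenby, Long and Reid [14] proved that an arithmetic Kleinian group is large if its virtual first Betti number is at least 4, and Cooper, Long and Reid [10] replaced 4 by 1. By the work of Agol [2] and Wise [23], every Kleinian group of finite co-volume is now known to be large.

None of these results says which covers exhibit largeness. They produce one cover, and hence others whose degrees are multiples of its degree. They do not show, for example, that a closed hyperbolic 3-manifold has a Haken cover of odd degree. We show that every sufficiently large degree occurs, with a free quotient of asymptotically the greatest possible rank.

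The *corank* ${\rm crk}(\Delta)$ of a group $\Delta$ is the largest rank of a free quotient. For a finitely generated group $\Gamma$, set
$$\kappa(\Gamma)=\sup_\Delta\frac{{\rm crk}(\Delta)-1}{[\Gamma:\Delta]},$$
where $\Delta$ runs over the finite index subgroups. This number is finite, and it is positive exactly when $\Gamma$ is large.

**Theorem 1.1.** *Let $\Gamma$ be a Kleinian group of finite co-volume, let $\kappa=\kappa(\Gamma)$ and let $\epsilon>0$. For every sufficiently large $n$, there is a subgroup $\Delta$ of index exactly $n$ such that*

*(i) $\Delta$ surjects onto a free group of rank at least $(\kappa-\epsilon)n$;*

*(ii) $\Gamma$ acts on the cosets of $\Delta$ as the alternating group $A_n$. In particular, $\Delta$ is maximal.*

*Moreover, there are at least $(n!)^{\kappa-\epsilon}$ such subgroups.*

The constant in (i) is sharp, since a subgroup of index $n$ has corank at most $\kappa n+1$.

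**Corollary 1.2.** *A closed orientable hyperbolic 3-manifold has connected Haken covers of all sufficiently large degrees. They can be chosen to have no intermediate covers, and to have first Betti number growing linearly in the degree.*

For regular covers we can prescribe the covering group. By the *rank* of a finite simple group we mean $n$ for $A_n$, and the Lie rank for a group of Lie type.

**Theorem 1.3.** *Let $\Gamma$ be a Kleinian group of finite co-volume, and let $E\subset\Gamma-\{1\}$ be finite. Then every finite simple group of sufficiently large rank is a quotient of $\Gamma$. The kernel can be chosen to be torsion-free, to be disjoint from $E$, and to surject onto a non-abelian free group.*

The bound on the rank is independent of the finite field. We show in §7 that it must depend on $\Gamma$, and that "rank" cannot be replaced by "order".

The quotients ${\rm PSL}(2,p)$, for infinitely many $p$, were found by Long and Reid [16]. Dunfield and Thurston asked whether every hyperbolic 3-manifold group has even one quotient $A_n$ with $n\ge5$ ([11], Question 7.6). Button [4] asked whether all but finitely many occur. Theorem 1.3 answers both questions. The closest earlier results that we know concern the $[3,5,3]$ Coxeter group [9], right-angled Coxeter groups [3] and Fuchsian groups [12].

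The proofs are not confined to dimension three.

**Theorem 1.4.** *Let $\Gamma$ be a non-elementary word-hyperbolic group that is virtually compact special and has no non-trivial finite normal subgroup. Then Theorem 1.3 holds for $\Gamma$. So does Theorem 1.1, with $\kappa$ replaced by some positive constant.*

In particular, such groups are fully residually alternating, which solves Problem 5.19(i) of Caprace [7]. Theorem 1.4 applies to all finitely generated non-elementary Fuchsian groups. For these, the existence of epimorphisms onto all simple classical groups of large rank is predicted by a probabilistic conjecture of Liebeck and Shalev [15]. We do not address the probabilistic statement.

We use the theorems of Agol and Wise as input, and our thresholds are not explicit. Joining coset diagrams along handles, and then isolating a cycle of prime length, is the method of Higman, Conder [8] and Everitt [12]. The passage from such diagrams to matrix groups follows an idea used for Hurwitz groups by Lucchini, Tamburini and Wilson [17], [18]. Those arguments start from explicit diagrams for explicit presentations. Our main task, carried out in §§2–4, is to produce a suitable diagram for an arbitrary $\Gamma$. In §5 we use it to generate alternating and classical groups, and in §6 we remove the resulting congruence condition on the degree.

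## 2. Small subgroups

**2.1** Throughout, $\Gamma$ is a group as in Theorem 1.1 (the *Kleinian case*) or Theorem 1.4 (the *cubical case*). Let $\overline\Gamma=\Gamma\cup\partial\Gamma$. In the Kleinian case this is the closure of a free orbit in $\mathbb H^3\cup S^2$. In the cubical case it is the Gromov compactification. We write $\Lambda(L)$ for the limit set of a subgroup $L$.

**Definition.** A subgroup $L$ is *small* if $\Lambda(L)\ne\partial\Gamma$ and $L$ is finitely generated (Kleinian case) or quasiconvex (cubical case).

We need the following theorem.

**Theorem 2.1.** (Agol [2], Wise [23], Haglund–Wise [13]) *Every small subgroup of $\Gamma$ is an intersection of finite index subgroups. In the Kleinian case, $\Gamma$ is large.*

We also use these standard facts about the convergence action of $\Gamma$ on $\overline\Gamma$ (see [22]).

(a) The space $\partial\Gamma$ is perfect. If $U,U'\subset\overline\Gamma$ are open and meet $\partial\Gamma$, then some $t\in\Gamma$ maps $\overline\Gamma-U$ into $U'$.

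(b) If $L$ is small, then $\Lambda(L)$ is nowhere dense in $\partial\Gamma$, and $L$ acts properly discontinuously on $\overline\Gamma-\Lambda(L)$. For finite $Z\subset\Gamma$, the set $LZ\cup\Lambda(L)$ is closed.

(c) A non-trivial element has nowhere dense fixed set in $\partial\Gamma$, and a non-trivial normal subgroup has limit set $\partial\Gamma$. This is where the absence of finite normal subgroups is used.

Call $\xi\in\partial\Gamma$ *generic* for a small subgroup $L$ if it has trivial stabiliser and $\Gamma\xi$ misses $\Lambda(L)$. Generic points are dense, by Baire's theorem. Given finitely many generic points in distinct $L$-orbits and a finite set $Z$, (b) provides arbitrarily small neighbourhoods of these points whose $L$-translates are pairwise disjoint and miss $LZ$.

**2.2** The next lemma is a form of Klein's combination theorem.

**Lemma 2.2.** *Let $G_0,\dots,G_m$ be small subgroups. Let $N_0,\dots,N_m$ be disjoint closed subsets of $\overline\Gamma$ whose union does not contain $\partial\Gamma$. Suppose that $g(\overline\Gamma-N_i)\subset N_i$ for all $g\in G_i-\{1\}$. Then $L=\langle G_0,\dots,G_m\rangle$ is the free product of the $G_i$, and is small. If $Z_i\subset\Gamma\cap N_i$ is $G_i$-invariant for each $i$, then $\bigsqcup_iG_i\backslash Z_i\to L\backslash\Gamma$ is injective.*

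*Proof.* A reduced word $g_1\cdots g_a$, with $g_j\in G_{i_j}$, maps $\overline\Gamma-N_{i_a}$ into $g_1(\overline\Gamma-N_{i_1})\subset N_{i_1}$. So it moves the open set $O=\overline\Gamma-\bigcup N_i$ off itself. Hence $L$ is the free product and $\Lambda(L)$ misses $O$.

Suppose that $lz=z'$ with $l\in L$, $z\in Z_i$ and $z'\in Z_j$. Absorbing a letter into $z$, we may assume that $l$ does not end in $G_i$. If $l=g_1\cdots g_a\neq1$, then $z'\in g_1(\overline\Gamma-N_{i_1})$. So $j=i_1$, and the point $g_1^{-1}z'$ of $Z_j$ lies outside $N_j$. This contradiction proves injectivity.

In the cubical case, fix $z\in\Gamma\cap O$ and let $l=g_1\cdots g_a$ be reduced. If $w=g_1\cdots g_j$ with $0<j<a$, then $w^{-1}z\in N_{i_j}$ and $w^{-1}lz\in N_{i_{j+1}}$. Geodesics joining two given disjoint closed subsets of $\overline\Gamma$ pass uniformly close to $1$. So a geodesic $[z,lz]$ passes uniformly close to every such $w$. Between the points near consecutive prefixes, it stays close to a coset $wG_i$, by quasiconvexity. Hence $L$ is quasiconvex. $\square$

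**Terminology.** Fix a finite presentation of $\Gamma$, with generating set $S$. In a *$\Gamma$-set*, $\Gamma$ acts on the right. We identify a $\Gamma$-set with its Schreier graph, which has an edge labelled $s$ from $y$ to $ys$ for each $s\in S$. A word $w$ determines a *$w$-path* at each vertex. A *relator loop* is such a path for a defining relator. We write $B(y,R)$ for the set of vertices within distance $R$ of $y$.

**Proposition 2.3.** *Let $L_0$ be small, let $o$ be the base vertex of $L_0\backslash\Gamma$, and let $R\ge1$. Then there are a finite transitive $\Gamma$-set $X_0$, a vertex $x$ and an element $t\in\Gamma$ with the following property. The vertex $x$ and the vertices $yt$, for $y\in B(x,R)$, are the images of $o$ under $\Gamma$-maps $L_0\backslash\Gamma\to X_0$ that embed $B(o,R)$ with pairwise disjoint images.*

*Proof.* Let $Z=\{z_1=1,z_2,\dots,z_m\}$ be coset representatives for $B(o,R)$, and let $\xi$ be generic for $L_0$. The points $z_i\xi$ lie in distinct $L_0$-orbits. So $\xi$ has an open neighbourhood $U$ such that the sets $lz_iU$, for $l\in L_0$ and $1\le i\le m$, are pairwise disjoint and miss $L_0Z$. Choose a closed neighbourhood $U'\subset U$ of $\xi$ such that $U-U'$ meets $\partial\Gamma$. Choose $t$ with $t(\overline\Gamma-U)\subset U'$.

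Apply Lemma 2.2 to
$$G_0=L_0,\qquad N_0=\overline\Gamma-\textstyle\bigcup_i z_iU,\qquad Z_0=L_0Z,$$
$$G_i=z_itL_0(z_it)^{-1},\qquad N_i=z_it(\overline\Gamma-U),\qquad Z_i=z_itL_0Z.$$
The maps $L_0\gamma\mapsto L\gamma$ and $L_0\gamma\mapsto Lz_it\gamma$ embed $B(o,R)$ disjointly in $L\backslash\Gamma$. By Theorem 2.1, the union of the images embeds in a finite quotient $X_0$ of $L\backslash\Gamma$. $\square$

## 3. Handles

A handle is a combinatorial substitute for an embedded lift, of degree one, of a fixed immersed surface.

**Definition.** A *pattern* is a finite connected subgraph $K$ of a Schreier graph, with its vertices partitioned into *side* 0 and *side* 1. The edges of $K$ joining the two sides are its *cut edges*. We require that each side spans a non-empty connected subgraph of $K$, and that every relator loop through a cut edge lies in $K$. A *handle* in a $\Gamma$-set is a label-preserving embedding of $K$, which we identify with its image.

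A relator loop through a cut edge of a handle lies in that handle, because a path is determined by its word and any one of its edges. Given disjoint handles, a path has a *label* in the free group on these handles. The label records the cut edges crossed, with exponent $+1$ from side 0 to side 1. Relator loops have trivial label, so the label depends only on the initial vertex and the element of $\Gamma$. For a single handle the label is an integer, the *crossing number*.

A handle in a transitive $\Gamma$-set is *non-separating* if some loop has non-zero crossing number. The graph then remains connected when the cut edges are deleted. So at every vertex there is a loop crossing the handle exactly once.

Let $\iota_1,\dots,\iota_m$ be disjoint handles and let $\pi\in S_m$. *Surgery* by $\pi$ is the following operation. For each cut edge of $K$, with endpoints $v$ on side 0 and $v'$ on side 1, replace its copy joining $\iota_j(v)$ to $\iota_j(v')$ by one joining $\iota_j(v)$ to $\iota_{j\pi}(v')$.

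**Lemma 3.1.** *Surgery produces a $\Gamma$-set. Each of its relator loops is either an original one or lies in the union of the modified handles.*

*Proof.* The map equal to $\iota_j$ on side 0 and to $\iota_{j\pi}$ on side 1 embeds $K$ in the new graph. The new edges are the cut edges of these embeddings. So a path that reads a relator and uses a new edge is the image of a relator loop in $K$, and is closed. $\square$

Suppose that a connected Schreier graph has two distinct ends. A minimal finite set of edges separating them has exactly two complementary components. A suitable finite subgraph is then a pattern with these as its cut edges.

**Proposition 3.2.** *There are a pattern $K$ and a small subgroup $L_0$ such that $L_0\backslash\Gamma$ contains a non-separating handle. In the Kleinian case, given any surjection $\theta$ from a finite index subgroup of $\Gamma$ onto a non-abelian free group $F$, we may take $K\subset(\ker\theta)\backslash\Gamma$.*

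*Proof.* **The Kleinian case.** By Theorem 2.1, such a $\theta$ exists. The group $F$ acts freely on the left of $Y=(\ker\theta)\backslash\Gamma$ with finite quotient, so the ends of $Y$ are those of $F$. Separate two ends of $Y$ as above, giving $K$. Each side determines a non-empty open set of ends. So some $f\in F$ has its repelling end on side 0 and its attracting end on side 1.

For large $N$, the pattern embeds in $\langle f^N\rangle\backslash Y$. A path from a vertex $y\in K$ to $f^Ny$ projects to a loop $\delta$ with crossing number 1. Let $L_0\le\Gamma$ consist of the elements read by loops in $K\cup\delta$ based at $y$. It is finitely generated, and $K\cup\delta$ embeds in $L_0\backslash\Gamma$.

By tameness [1], [5] and the covering theorem [6], a finitely generated subgroup with limit set $S^2$ has finite index or is a virtual fibre subgroup. A conjugate of $L_0$ lies in $\theta^{-1}\langle f\rangle$, so either possibility would make $F$ virtually soluble. Hence $L_0$ is small.

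**The cubical case.** By Sageev [20], there is a half-space stabiliser $H$, in a cocompactly cubulated finite index subgroup of $\Gamma$, such that $H\backslash\Gamma$ has more than one end. This $H$ is quasiconvex of infinite index, hence small. Separate two ends, giving $K$. Let $A\subset\Gamma$ be the inverse image of the component containing side 1, and let $\tilde K$ be the inverse image of the vertex set of $K$.

There are $a_i\in A$ with $d(a_i,H)=d(a_i,1)\to\infty$. By quasiconvexity, they accumulate at some $\xi\notin\Lambda(H)$. Geodesics between points close to $\xi$ miss $\tilde K$, so all elements of $\Gamma$ close to $\xi$ lie in $A$. The same argument applies to $\Gamma-A$.

Using nearby generic points, we find open sets $U^\pm$ meeting $\partial\Gamma$, with $U^+\cap\Gamma\subset A$ and $U^-\cap A=\emptyset$, whose $H$-translates are pairwise disjoint and miss $\tilde K$. Choose closed neighbourhoods $N^\pm\subset U^\pm$ of boundary points, such that $U^--N^-$ meets $\partial\Gamma$. Choose $\delta\in\Gamma$ with $\delta(\overline\Gamma-N^-)\subset N^+$. Apply Lemma 2.2 to $H$ and $\langle\delta\rangle$, with the closed sets $\overline\Gamma-(U^+\cup U^-)$ and $N^+\cup N^-$. Then $L_0=H*\langle\delta\rangle$ is small, and $K$ embeds in $L_0\backslash\Gamma$.

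Pick $z\in\Gamma\cap(U^--N^-)$. For $l\in L_0$, we have $lz\in A$ exactly when the reduced word of $l$ begins $h\delta^j$, with $j>0$ and $h\in H$ possibly trivial. A path from $z$ to $\delta z$ projects to a loop with crossing number
$$\sum_{Hl\in H\backslash L_0}\big(1_A(l\delta z)-1_A(lz)\big).$$
Only the coset $H$ contributes, and the sum is 1. $\square$

From now on we fix $K$ and $L_0$ as in Proposition 3.2, and a finite set $E\subset\Gamma-\{1\}$.

## 4. A cover with controls and ports

In this section we construct the finite cover from which all the others are built.

**Theorem 4.1.** *There is a finite transitive $\Gamma$-set $X$, with a vertex $x$ and disjoint handles $C_1,\dots,C_5$ (the controls) and $Q_1,\dots,Q_h$ (the ports), such that the following hold.*

*(i) $X$ remains connected when the cut edges of all the controls and ports are deleted.*

*(ii) If an invariant equivalence relation on $X$ identifies $Q_1(v),\dots,Q_h(v)$ for some vertex $v$ of $K$, then it has only one class.*

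*(iii) There are an integer $e\geq1$ and a word $g$, acting trivially on $X$, such that no $g$-path crosses both a control and a port. In the free group on the controls, the label of the $g$-path at $x$ is conjugate to $C_1^{-e}C_2^e$. The label of every other $g$-path is conjugate to a power of a single control.*

*(iv) $X$ has a subgraph $\Theta$ disjoint from the controls and ports. It contains two disjoint handles, and is connected even after their cut edges are deleted. Each element of $E$ is read by a non-closed path in $\Theta$.*

The main point is that (iii) singles out one vertex. To achieve this we must exclude symmetries that might appear when Theorem 2.1 is applied.

Let $\delta$ be a word whose path at $o\in L_0\backslash\Gamma$ is a loop crossing the handle exactly once, positively. Choose $R_0$ so that $B(o,R_0)$ contains this loop and the handle. By (c), the action on $L_0\backslash\Gamma$ is faithful. So we may also assume that this ball contains a non-closed path reading each element of $E$. Let $\nu$ be the length $|\delta|$ times the number of cut edges of $K$, and set $R=R_0+\nu|\delta|$.

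Apply Proposition 2.3. It gives $X_0$, with a handle $D$ in $B(x,R)$ and a handle $D_y$ in $B(yt,R)$ for each $y\in B(x,R)$. Each ball contains its own copy of the loop $\delta$. So $X_0$ remains connected when all their cut edges are deleted.

Let $\Gamma_1$ be the kernel of the action on $X_0$, and let $e=[\Gamma:\Gamma_1]$. Let $c'$ and $c''$ denote crossing number with $D$ and $D_x$ respectively. For an integer combination $c$ of these and a vertex $y$, let $c_y\colon\Gamma_1\to\mathbb Z$ be the homomorphism obtained by evaluating $c$ on loops at $y$. Note that
$$c_{yw}(\gamma)=c_y(w\gamma w^{-1}).\tag{1}$$

**Lemma 4.2.** *For some integer $\lambda$, the combination $c=c'+\lambda c''$ satisfies $c_y\notin\{0,c_x,-c_x\}$ for all $y\ne x$.*

*Proof.* Suppose that $c'_y=\pm c'_x$. Then $c'_y(\delta^e)=\pm e$. So if the $\langle\delta\rangle$-orbit of $y$ has length $j$, the $\delta^j$-loop at $y$ has crossing number $\pm j$ with $D$.

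A cut edge and a position in the word $\delta$ determine at most one $\delta$-path. Hence all the $\delta$-paths in $X_0$ together cross $D$ at most $\nu$ times, and so $j\le\nu$. As the $\delta^j$-loop meets $D$, we deduce that $y\in B(x,R)$.

Suppose that also $c''_y=\pm c''_x$. By (1), $c''_{yt}=\pm c''_{xt}$. The same argument, applied to $D_x$, gives $yt\in B(xt,R)$. But the balls $B(yt,R)$, for $y\in B(x,R)$, are disjoint. Therefore $y=x$.

It follows that, for each $y\ne x$ and each sign, the equation $c_y=\pm c_x$ holds for at most one $\lambda$. Choose $\lambda$ avoiding these values. Finally, $c_x(\delta^e)=e$, so no $c_y$ is zero, by (1). $\square$

*Proof of Theorem 4.1.* Let $X_\infty=X_0\times\mathbb Z$ be the infinite cyclic cover defined by $c$. We call the second coordinate the *height*. Since $c$ vanishes on loops within each handle, each $D_y$ lifts to a family of disjoint handles indexed by $\mathbb Z$. The $\delta$-loop at $x$ misses every $D_y$ and has $c=1$. So $X_\infty$ remains connected when the cut edges of all these lifts are deleted.

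Fix $T=D_y$ for some $y\ne x$, and let $T^{(j)}$ be its lift at height $j$. Let $\tau$ be a word whose path at $x$ is a loop crossing $T$ once, positively, and crossing none of the other handles of $X_0$. Put
$$u=\delta^e\tau^e\delta^{-e}\tau^{-e}.$$
This lies in $[\Gamma_1,\Gamma_1]$, so it acts trivially on $X_\infty$. With respect to the lifts of $T$, its label at $(x,j)$ is $(T^{(j+e)})^e(T^{(j)})^{-e}$.

A free abelian group is not the union of the kernels of finitely many non-zero homomorphisms to $\mathbb Z$. So Lemma 4.2 gives $\gamma\in\Gamma_1$ such that
$$\sigma=c_x(\gamma)>0,\qquad c_y(\gamma)\notin\{0,\sigma,-\sigma\}\quad\text{for all }y\neq x.$$
For a large integer $N$, set
$$g=u\gamma^Nu\gamma^{-N},\qquad C_1=T^{(0)},\qquad C_2=T^{(N\sigma+e)}.$$
Then $g$ acts trivially on $X_\infty$.

Let $\mu(y,j)$ be the label of the $u$-path at $(y,j)$ with respect to $C_1$ and $C_2$. For large $N$ it is a power of one of them. It is trivial unless $j$ is within a distance of $\{0,N\sigma\}$ that is bounded independently of $N$. The label of the $g$-path at $(y,j)$ is
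$$\mu(y,j)\cdot w\,\mu\big(y,j+Nc_y(\gamma)\big)\,w^{-1},\tag{2}$$
where $w$ is the label of the $\gamma^N$-path at $(y,j)$.

If $y\neq x$ and $N$ is large, then at most one of the two values of $\mu$ in (2) is non-trivial, by the choice of $\gamma$. If $y=x$, then $\mu(x,j)\ne1$ exactly when $j\in\{-e,0,N\sigma,N\sigma+e\}$. So both values are non-trivial only when $j=0$, and then they are $C_1^{-e}$ and $C_2^e$. The $\gamma^N$-path at $(x,0)$ climbs at a linear rate. It can meet $C_1$ only near its start, and $C_2$ only near its end. Hence $w=C_1^aC_2^b$ for some $a$ and $b$, and (2) is conjugate to $C_1^{-e}C_2^e$.

Fix such an $N$. Let $C_3,C_4,C_5$ be three more lifts of $T$. As ports, take one lift of every $D_y$ and a second lift of $T$. Place these new handles so far from each other, and from $C_1$ and $C_2$, that a $g$-path meeting one of them meets no other control or port.

There is a finite subgraph $\Theta\subset X_\infty$ as in (iv). Take two lifts of $T$ and the required paths for $E$, and add enough connecting paths. Then translate the result vertically, away from the controls and ports.

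Finally, let $X=X_0\times\mathbb Z/m$, with base vertex $(x,0)$. Here $m$ is a prime so large that $\Theta$, the controls, the ports and all $g$-paths meeting them lie in an interval of fewer than $m$ heights. Then (i), (iii) and (iv) hold.

Consider a relation as in (ii). It identifies a vertex with a non-trivial vertical translate, because two ports are lifts of $T$. Vertical translation commutes with the transitive action of $\Gamma$, and $m$ is prime. So the relation collapses each fibre of $X\to X_0$, and descends to $X_0$. There it identifies all the vertices $D_y(v)$. These have the form $ytw$ for a fixed word $w$, so it identifies all $y\in B(x,R)$. In particular, $x$ is equivalent to $xs$ for every $s\in S$. The class of $x$ is therefore invariant, and is the whole of $X_0$. $\square$

## 5. Generating alternating and classical groups

**5.1** Fix $X$ as in Theorem 4.1. Write $d=|X|$ and $[k]=\{1,\dots,k\}$. A finite $\Gamma$-set is *even* if $\Gamma$ acts on it by even permutations.

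**Definition.** Let $W$ be a finite even $\Gamma$-set, possibly empty, with a chosen handle in each of its $b$ orbits. Let $k\ge2(h+b)+6$ be even. The *assembly* $\Xi=\Xi(k,W)$ is obtained from $(X\times[k])\sqcup W$ by surgery, using a 3-cycle, on each of the following triples of handles:

* $Q_1\times\{j\}$, $Q_i\times\{j\}$, $Q_i\times\{j+1\}$, with one triple for each $i=2,\dots,h$;
* $Q_1\times\{j\}$, $Q_1\times\{j+1\}$ and the chosen handle, with one triple for each orbit of $W$.

Different triples use disjoint pairs $\{j,j+1\}$, none containing $k$. We write $\rho_0$ for the resulting action. It is even, because $k$ and $W$ are even and the surgeries multiply each generator by 3-cycles.

**Lemma 5.1.** *The $\rho_0(\Gamma)$-conjugates of the groups ${\rm Alt}(\{y\}\times[k])$, for $y\in X$, generate ${\rm Alt}(\Xi)$.*

*Proof.* The alternating groups of two overlapping sets, each of size at least 3, generate the alternating group of the union. So it suffices to show that the invariant equivalence relation $\equiv$ generated by the sets $\{y\}\times[k]$ has one class.

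The copy $X\times\{k\}$ is untouched by surgery, so $\equiv$ induces an invariant relation on $X$. Suppose the letter $s$ reads a cut edge of $K$ from $v$ on side 0 to $v'$. Consider the triple involving $Q_i$. Applying $\rho_0(s)$ to $(Q_1(v),j)\equiv(Q_1(v),k)$ gives $(Q_i(v'),j)\equiv(Q_1(v'),k)$.

By Theorem 4.1(ii), $X\times[k]$ lies in one class. This class is invariant, since it contains $X\times\{k\}$. After surgery, every vertex of $W$ is joined to $X\times[k]$ by a path. So the class is all of $\Xi$. $\square$

**5.2** Let $V$ be a vector space over a finite field, carrying either no form or a non-degenerate hermitian, symplectic or quadratic form. Write ${\rm Cl}(V)$ for ${\rm SL}(V)$, ${\rm SU}(V)$, ${\rm Sp}(V)$ or $\Omega(V)$ respectively. In large dimension this group is quasisimple, and is the derived group of the isometry group (see [21]).

We treat two settings together.

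* In the *permutation setting*, $V=\Xi$ is an assembly, $V_y=\{y\}\times[k]$, $P=A_k$ and $G={\rm Alt}(\Xi)$.
* In the *linear setting*, we have an assembly $\Xi=\Xi(k,W)$, and possibly a second one $\Xi'=\Xi(k',W')$. For non-zero spaces $U$ and $U'$ of the same kind, put
$$V=U^{\Xi}\perp U'^{\,\Xi'},\qquad V_y=U^{\{y\}\times[k]}\perp U'^{\,\{y\}\times[k']},$$
$$P={\rm Cl}(U^k\perp U'^{\,k'}),\qquad G={\rm Cl}(V).$$
The action $\rho_0$ permutes the coordinates.

When there is no second assembly, set $\Xi'=\emptyset$ and $k'=0$. Let $P_y$ be the copy of $P$ acting on $V_y$ and fixing the other coordinates. For large $k$, the groups $P_y$, ${\rm Alt}(\Xi)$ and ${\rm Alt}(\Xi')$ are perfect, so they lie in $G$.

Given $p_1,\dots,p_5\in P$, define $\rho(s)=a_s\rho_0(s)\in G$ for $s\in S$. Here $a_s\in\prod_yP_y$ has $y$-component $p_i^{\pm1}$ if the edge from $y$ to $ys$ in $X$ has label $C_i^{\pm1}$, and has trivial $y$-component otherwise. In the permutation setting, this is surgery by $p_i$ on the $k$ copies of $C_i$. Extend $\rho$ to words. The definition gives the following.

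$(*)$ If the $w$-path in $X$ from $y$ to $y'$ crosses no port, then $\rho(w)$ maps $V_y$ to $V_{y'}$ by the label of the path, evaluated at $p_1,\dots,p_5$. It maps the remaining coordinates (or their span) to the remaining coordinates (or their span).

**Lemma 5.2.** *Let $w$ be a word acting trivially on $X$, such that no $w$-path crosses both a control and a port. Let $X_w$ be the set of vertices whose $w$-path crosses a control. Then $\rho(w)$ acts on each $V_y$, for $y\in X_w$, by the evaluated label. It agrees with $\rho_0(w)$ on all other coordinates.*

*Proof.* The first statement is $(*)$. For each prefix $w'$ of $w$, the permutation $\rho_0(w')$ carries the coordinates over $X_w$ onto those over $X_ww'$. So it carries any other coordinate to one that is not over $X_ww'$. The next letter of $w$ can cross a control only from a vertex of $X_ww'$. The second statement follows by induction on the length of $w'$. $\square$

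Applying this to the relators shows that $\rho$ defines a homomorphism $\Gamma\to G$.

**Theorem 5.3.** *There is $n_0$, depending only on the data of Theorem 4.1, with the following property. If $n=|\Xi|+|\Xi'|\ge n_0$ and $k\ge n^{2/3}$, then $p_1,\dots,p_5$ can be chosen so that $\rho(\Gamma)=G$.*

*Proof.* The primes dividing the order of a permutation of $n$ points have sum at most $n$. By Chebyshev's estimates, the primes $\ell$ with
$$2e+1<\ell\le k/(2e+1)$$
have sum at least a constant times $k^2/\log k$. This exceeds $n$ when $n$ is large. Choose such an $\ell$ that does not divide the order of $\rho_0(g)$.

Choose distinct points $a_i,b_i\in[k]$, indexed by $i\in\mathbb Z/\ell$. Let each of $p_1,p_2\in A_k\le P$ be a product of $\ell$ disjoint $(2e+1)$-cycles, arranged so that
$$a_ip_1^{-e}=b_i,\qquad b_ip_2^{e}=a_{i+1}.$$
Then $p_1^{-e}p_2^e$ has a cycle of length $\ell$.

Every non-abelian finite simple group other than ${\rm PSU}(3,3)$ is generated by three involutions [19]. Since $P$ is quasisimple, it is therefore generated by three elements $p_3,p_4,p_5$ of 2-power order. All five $p_i$ have order prime to $\ell$.

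By Lemma 5.2 and Theorem 4.1(iii), $\rho(g)$ acts on $V_x$ as a $P$-conjugate of $p_1^{-e}p_2^e$. On the remaining coordinates it has order prime to $\ell$. So some power of $\rho(g)$ is an element of $P_x$ of order $\ell$. This element is conjugate to a non-trivial permutation of coordinates, and so is not central in $P_x$.

By Theorem 4.1(i), for each $i$ there is a loop at $x$ crossing $C_i$ once, and no other control or port. By $(*)$, its image under $\rho$ normalises $P_x$ and acts on it as conjugation by $p_i$. So $\rho(\Gamma)\cap P_x$ is a non-central normal subgroup of $P_x$, and hence equals $P_x$.

Conjugating along paths that cross no control or port, we obtain $P_y\le\rho(\Gamma)$ for every $y$. So $\rho(\Gamma)$ contains each $a_s$, and therefore contains $\rho_0(\Gamma)$. By Lemma 5.1, it contains ${\rm Alt}(\Xi)\times{\rm Alt}(\Xi')$. This completes the proof in the permutation setting.

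In the linear setting, it follows that $\rho(\Gamma)$ contains ${\rm Cl}(V_I)$ whenever $V_I$ is the span of $k$ coordinates from $\Xi$ and $k'$ from $\Xi'$. If $G={\rm SL}(V)$, these subgroups contain all the elementary matrices, and we are done.

Otherwise, fix a hyperbolic pair $v,v'$ in the span of three coordinates from $\Xi$. Let $J$ and $J'$ be the unipotent radicals of the stabilisers of $\langle v\rangle$ and $\langle v'\rangle$. Opposite unipotent radicals generate a normal subgroup, so $G=\langle J,J'\rangle$. There is a natural surjection from $J$ onto the additive group of $\langle v,v'\rangle^\perp$, whose kernel is supported on $\langle v,v'\rangle$. If $I$ includes our three coordinates, then $J\cap{\rm Cl}(V_I)$ contains this kernel and maps onto $V_I\cap\langle v,v'\rangle^\perp$. These subspaces span $\langle v,v'\rangle^\perp$. So $J\le\rho(\Gamma)$, and likewise $J'\le\rho(\Gamma)$. $\square$

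## 6. Largeness in every degree

With $W$ empty, Theorem 5.3 gives only degrees divisible by $2d$. However, a single alternating quotient supplies the pieces needed for all other degrees.

**Lemma 6.1.** *There is a constant $C$ with the following property. Let $W_0$ be empty, or a finite transitive $\Gamma$-set with a chosen handle. For every $n\ge|W_0|+C$, there is an assembly $\Xi(k,W)$ with $n$ points, such that $W\supset W_0$ and $|W-W_0|\le C$.*

*Proof.* Apply Theorem 5.3 in the permutation setting, with $W$ empty and $k$ twice a large prime. This gives a $\Gamma$-set of size $n_1=dk$ on which $\Gamma$ acts as $A_{n_1}$. The $k$ copies of $\Theta$ provide at least $2d$ disjoint handles $\iota_1,\iota_2,\dots$ in it.

For each prime $p$ dividing $2d$, let $q\le2d$ be the largest power of $p$ dividing $n_1$. Let $W_p$ be the set of $q$-element subsets of this $\Gamma$-set. It is transitive, and it is even because $A_{n_1}$ is perfect. It contains the handle
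$$v\mapsto\{\iota_1(v),\dots,\iota_q(v)\}.$$
Its size $\binom{n_1}{q}$ is prime to $p$, by Lucas's theorem. So the numbers $|W_p|$ generate $\mathbb Z/2d$. Every residue modulo $2d$ is therefore the size of a disjoint union of boundedly many copies of the $W_p$.

There are only finitely many homomorphisms $\Gamma\to\{\pm1\}$. For each one that is the sign of a finite transitive $\Gamma$-set containing a handle, fix such a set. If $W_0$ is not even, add the fixed set with the same sign. Then add copies of the $W_p$, to obtain an even $\Gamma$-set $W$ with $|W|\equiv n$ modulo $2d$. Now $k=(n-|W|)/d$ is even, and it is large enough if $C$ is. $\square$

**Theorem 6.2.** *Let $\theta$ be a surjection from a subgroup of index $i$ in $\Gamma$ onto a free group $F$ of rank $r\ge2$. Suppose that $Y=(\ker\theta)\backslash\Gamma$ contains a handle. Then the conclusion of Theorem 1.1 holds with $\kappa$ replaced by $(r-1)/i$.*

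*Proof.* Implied constants below are independent of $n$. Let $m=\lfloor(n-n^{3/4})/i\rfloor$. Only finitely many elements of $F$ fail to move the handle off itself. Fix a ball about $1$ in the Cayley tree of $F$ containing all of them.

Complete this ball to a Schreier graph $\mathcal S$ for $F$ on $m$ vertices, as follows. Extend the first generator to a fixed $m$-cycle, and extend the others to arbitrary permutations. There are at least $((m-O(1))!)^{r-1}$ choices. They have distinct base point stabilisers $F'$, because a permutation that fixes a point and commutes with an $m$-cycle is trivial. For each choice, $W_0=F'\backslash Y$ is a transitive $\Gamma$-set of size $im$ in which the handle embeds.

Apply Lemma 6.1 to $W_0$. The resulting $k$ is $n^{3/4}/d+O(1)$, so Theorem 5.3 applies for large $n$. We obtain an action $\rho$ of $\Gamma$ on $\Xi$ with image $A_n$. Let $\Delta$ be a point stabiliser.

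We first bound the corank of $\Delta$. An $F$-equivariant map from $Y$ to the Cayley tree descends to a map of graphs $W_0\to\mathcal S$. This map is surjective on fundamental groups and kills relator loops. The image of the handle is a connected subgraph of bounded size. Collapse it to a point $*$, giving a graph $\overline{\mathcal S}$ of rank $(r-1)m-O(1)$.

Map the Schreier graph of $\rho$ to $\overline{\mathcal S}$ as follows. On the edges of $W_0$ outside the handle, use the map just constructed. Send everything else to $*$. By Lemma 3.1, all relator loops are killed, so we obtain a homomorphism $\Delta\to\pi_1(\overline{\mathcal S})$.

The vertices $X\times[k]$ span a connected subgraph, by Theorem 4.1(i) and because $p_1,\dots,p_5$ generate $A_k$. Both sides of the handle of $W_0$ are joined to this subgraph. So any loop in $W_0$ can be rerouted around the deleted cut edges without changing its image in $\overline{\mathcal S}$. The homomorphism is therefore surjective, and
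$${\rm crk}(\Delta)\ge(r-1)m-O(1)=\Big(\frac{r-1}{i}-o(1)\Big)n.$$

Finally, the pointed $\Gamma$-set $W_0$ determines $F'$. It can be recovered from $\Delta\backslash\Gamma$ by changing boundedly many edges and choosing a vertex. So each $\Delta$ arises from at most $n^{O(1)}$ choices. By Stirling's formula, the number of subgroups obtained is at least
$$n^{-O(1)}\big((m-O(1))!\big)^{r-1}=(n!)^{(r-1)/i-o(1)}.\qquad\square$$

*Proof of Theorem 1.1.* Choose $\theta$ with $r\geq 2$ and $(r-1)/i>\kappa-\epsilon/2$. Choose $K\subset(\ker\theta)\backslash\Gamma$ by Proposition 3.2, and apply Theorem 6.2. $\square$

Corollary 1.2 follows, since a closed orientable irreducible 3-manifold with positive first Betti number is Haken.

In the cubical case, labels with respect to the two handles of $\Theta$ define a surjection $\theta$ from a point stabiliser of $X$ onto a free group of rank 2. Loops within a handle have trivial label, so these handles lift to $(\ker\theta)\backslash\Gamma$. Theorem 6.2 now gives the second assertion of Theorem 1.4.

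## 7. Simple covering groups

We now prove Theorem 1.3. The same proof gives the first assertion of Theorem 1.4.

*Proof of Theorem 1.3.* Enlarge $E$ so that it meets each of the finitely many conjugacy classes of non-trivial torsion elements. A simple group of large rank is either alternating, or the quotient of some ${\rm Cl}(V)$ by its centre. By the classification of forms over finite fields [21], we may choose $U$ and $U'$ as follows.

| Type | $U$ | $U'$ |
|---|---|---|
| linear | a line | not needed |
| unitary | a non-degenerate line | not needed |
| symplectic | a hyperbolic plane | not needed |
| orthogonal, odd characteristic | the form $x^2$ | the form $ax^2$, with $a$ a non-square |
| orthogonal, characteristic 2 | a hyperbolic plane | an anisotropic plane |

Odd-dimensional orthogonal groups in characteristic 2 are isomorphic to symplectic groups, and are counted with them.

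Use Lemma 6.1 to fix, once and for all, an assembly $\Xi'$ of odd size $n'$. Every $V$ of large dimension is isometric to $U^n$ or to $U^{n-n'}\perp U'^{\,n'}$ for some $n$. By Lemma 6.1 with $W_0$ empty, there is an assembly $\Xi$ of the required size, $n$ or $n-n'$, with $k=n/d-O(1)$. Theorem 5.3 gives a surjection $\rho\colon\Gamma\to{\rm Cl}(V)$ as soon as $n$ exceeds a bound independent of the field.

Let $\Gamma'$ be the kernel of the induced surjection onto the simple group. Fix a line in $U$, and send each vertex $y$ of $\Theta$ to the copy of this line in the coordinate $(y,1)$. Since $\Theta$ misses the controls and ports, this embeds $\Theta$ in the $\Gamma$-set of lines of $V$.

Each element of $E$ therefore moves a line. So $\Gamma'$ misses $E$, and is torsion-free. Using the two handles of $\Theta$, we see that the stabiliser of one of these lines surjects onto a free group of rank 2. As $\Gamma'$ has finite index in this stabiliser, it too has a non-abelian free quotient.

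For alternating groups the argument is the same, with points in place of lines. $\square$

We end with two examples showing that the hypothesis on the rank cannot be relaxed.

**Example 7.1.** The bound must depend on $\Gamma$. For $N\ge2$, the manifold obtained by $1/N$ surgery on the figure-eight knot is hyperbolic. In any quotient of its fundamental group with exponent dividing $N$, the surgery relation kills the meridian, so the quotient is trivial. Taking $N=n!$ gives a manifold with no connected cover of any degree from 2 to $n$, and no non-trivial quotient of order at most $n$.

**Example 7.2.** Large order is not enough. The orientation-preserving subgroup of the $[3,5,3]$ Coxeter group has generators $a,b,c$ such that $a$, $b$, $c$, $a^{-1}b$, $a^{-1}c$ and $b^{-1}c$ all have order 2, 3 or 5. In any representation into ${\rm SL}(2,2^f)$, these six elements have traces in $\mathbb F_4$. By the usual trace identities, ${\rm tr}(abc)$ has degree at most 2 over $\mathbb F_4$, and so all traces lie in $\mathbb F_{16}$. Hence the simple group ${\rm SL}(2,2^f)$ is not a quotient for any $f>4$.
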